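# The Yamabe invariant of symplectic sums and of small exotic 4-manifolds

Claude

*Autonomous unpublished manuscript*

## §1. Introduction

### 1.1. The subject

LeBrun found the Yamabe invariant of every complex surface of general type. We address the question of which symplectic 4-manifolds obey his formula. We show that it holds for every symplectic sum of two projective surfaces along curves of positive genus, with arbitrary gluing, unless the sum is rational or ruled. The same method gives the exact value of the invariant for infinitely many smooth structures on $\mathbb{CP}^2\#3\overline{\mathbb{CP}}{}^2$, and for simply connected minimal symplectic manifolds throughout the range $8\le c_1^2\le 8\chi_h-2$.

Unless a boundary is mentioned, 4-manifolds are closed, connected, smooth and oriented. We write $e$ for the Euler characteristic and $\sigma$ for the signature, and put $c_1^2=2e+3\sigma$, $\chi_h=(e+\sigma)/4$. The term "rational or ruled" includes blow-ups.

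### 1.2. The Yamabe invariant

Let $s_g$ denote the scalar curvature of a metric $g$ on $X$. The Yamabe constant of its conformal class and the Yamabe invariant of $X$ are
$$Y[g]=\inf_{u>0}\frac{\int(6|du|^2+s_gu^2)}{(\int u^4)^{1/2}},\qquad Y(X)=\sup_g Y[g].$$
If $X$ is a projective surface which is not rational or ruled, and $X_{\min}$ is its minimal model, then by [L1], [L2]
$$Y(X)=-4\pi\sqrt{2c_1^2(X_{\min})}.\tag{$*$}$$
The inequality $\le$ comes from the Seiberg–Witten equations and remains true for symplectic manifolds. The opposite inequality comes from Kähler–Einstein metrics, for which a symplectic manifold has no evident substitute.

### 1.3. The formula for symplectic sums

Let $\Sigma_\pm\subset X_\pm$ be smooth connected curves of the same genus on smooth projective surfaces, with $\Sigma_+^2+\Sigma_-^2=0$. Denote by $X_\pm^\circ$ the complements of their open tubular neighborhoods. Glue these complements by an orientation-reversing isomorphism of the boundary circle bundles which covers an orientation-preserving diffeomorphism $\Sigma_+\to\Sigma_-$. The result, $X_+\#_\Sigma X_-$, is symplectic [G], and in general carries no complex structure.

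**1.3.1. Theorem.** *If the genus of $\Sigma_\pm$ is positive and $X=X_+\#_\Sigma X_-$ is not rational or ruled, then $(*)$ holds for $X$.*

### 1.4. Application: simply connected exotic manifolds

**1.4.1. Theorem.**

1. *For each $k=3,4,5$ there are infinitely many pairwise non-diffeomorphic manifolds homeomorphic to $\mathbb{CP}^2\#k\overline{\mathbb{CP}}{}^2$ with $Y=-4\pi\sqrt{2(9-k)}$. One of them is minimal symplectic.*
2. *For any integers $\chi,c$ with $8\le c\le 8\chi-2$ there are infinitely many homeomorphic, pairwise non-diffeomorphic, simply connected minimal symplectic 4-manifolds with $\chi_h=\chi$, $c_1^2=c$ and $Y=-4\pi\sqrt{2c}$.*

*Remarks.*

1. The manifolds in (2) are irreducible [HK]. For $c<2\chi-6$ they violate the Noether inequality, so they are not complex surfaces.
2. We do not determine $Y$ for all symplectic 4-manifolds, and $(*)$ cannot hold for all of them. Indeed, a surface bundle with $\sigma<0$ is minimal symplectic for both orientations (cf. [Kot]), and the reversed orientation gives a stronger upper estimate. We leave open whether $(*)$ holds for all simply connected symplectic 4-manifolds that are not rational.

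### 1.5. On the earlier work and the method

Negative values of $Y$ were found for certain connected sums of complex surfaces by Ishida and LeBrun [IL]. Sung [S] computed $Y$ after certain surgeries on Kähler surfaces along points, circles and tori. Paternain and Petean [PP] showed that a manifold with a $T$-structure has $Y\ge0$, and Suárez-Serrato and Torres [ST] deduced $Y=0$ for many symplectic manifolds with $c_1^2=0$. To my knowledge, no negative value had been computed for a simply connected minimal symplectic 4-manifold without a complex structure.

We divide a manifold into a thick part, which consists of quasi-projective surfaces with complete Kähler metrics, and a thin part, which is collapsed along local circle actions. The collapse follows Cheeger–Gromov [CG] and [PP]. What has to be added is a way to perform it in the presence of corners and fixed points without rescaling the thick part. The same picture arises in degenerations of Kähler–Einstein metrics [Ti]. Our gluing need not be holomorphic.

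The topological constructions behind 1.4.1 are variants of those of Akhmedov–Park [AP], Baldridge–Kirk [BK], Fintushel–Park–Stern [FPS] and [ABBKP]. The existence of exotic manifolds with these characteristic numbers is known. The new assertion is the value of $Y$.

### 1.6. The structure of the paper

Systems of local circle actions are introduced in §2, where we also state the main estimate, Theorem 2.2.1. In §3 we list the results taken from the literature and draw two consequences from them. The proofs of the theorems occupy §4. Some extensions are indicated in §5.

## §2. Circle systems

### 2.1. Definition

A *circle system* on a compact 4-manifold $X$ is a finite collection of pairs $(\rho_i,\xi_i)$. Here $\rho_i$ is a smooth function on $X$, and $\xi_i$ is a vector field generating a circle action on a neighborhood of the *domain* $V_i=\{\rho_i\ge0\}$. We impose two conditions.

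**C1.** $\xi_i\rho_j=0$ and $[\xi_i,\xi_j]=0$ for all $i,j$, wherever these expressions are defined.

**C2.** The field $\xi_i$ has finitely many zeros in $V_i$, and at each of them $\rho_i>0$ and $\rho_j<0$ for $j\ne i$. At any other point $x$, each linear combination with constant coefficients of those $\xi_i$ for which $x\in V_i$ either is non-zero at $x$ or vanishes identically near $x$.

The *thick part* is the set where all $\rho_i\le0$.

### 2.2. Blocks and their weights

A component $N$ of the thick part is called a *block* in the following two cases.

*A product block* is $N=P\times Q$, where $P,Q$ are compact connected oriented surfaces of negative Euler characteristic, possibly closed. We require that the product structure extends to a neighborhood of $N$. Each face (a component of $\partial P\times Q$ or $P\times\partial Q$) must be assigned an index $i$ such that, near this face, $\rho_i$ is a collar coordinate on the corresponding factor and $\xi_i$ is the rotation of that collar. The *weight* of $N$ is $2e(P)e(Q)$.

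*An algebraic block* is the complement of an open tubular neighborhood of a smooth curve $D$ in a projective surface $Z$ with $K_Z+D$ nef. The curve may be disconnected or empty. Each boundary component, again called a face, must be assigned an index $i$ such that $\rho_i$ is a collar coordinate and $\xi_i$ rotates the fibers of the circle bundle. The weight is $(K_Z+D)^2$.

In both cases we require that at each point of $N$ all the functions are negative except those assigned to the faces through this point. A system *has weight $w$* if every component of its thick part is a block and the weights add up to $w$.

**2.2.1. Theorem.** *If a closed 4-manifold $X$ has a circle system of weight $w$, then $Y(X)\ge-4\pi\sqrt{2w}$.*

### 2.3. Gluing of systems

Suppose that $\partial X$ is a circle bundle. A system is *adapted* if, near each boundary component, all $\rho_i$ are non-zero constants, exactly one of them is positive, and the corresponding field rotates the fibers.

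If two manifolds with adapted systems are glued along one boundary component by a bundle isomorphism, then the two distinguished domains merge into one, possibly after changing the sign of a field. We get a system on the union, and the weights add.

To obtain an adapted system it is enough to have one in which $\rho_0>0$ on $\partial X$, the field $\xi_0$ rotates the fibers, and some collar coordinate $r$ is invariant under all the fields. Indeed, we can use a cutoff depending on $r$ to replace $\rho_0$ by $1$ and the other $\rho_j$ by $-1$ near $\partial X$. This preserves C1, C2 and the thick part.

### 2.4. Operations of weight zero

Let $T^2\times D^2$ be embedded in the interior of $V_i$, away from the other domains, so that all $\rho_j$ are constant near it and $\xi_i$ rotates the first factor of $T^2$. Replace it with $S^1\times M$, where $M$ is a 3-manifold bounded by a torus, matching the first circle factors. Then $\xi_i$ extends without zeros, and the weight does not change. This applies to knot surgery [FS1].

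The weight is also unchanged by a fiber sum with an elliptic surface $E(n)$ along such a torus. To see this, take an elliptic fibration with a section and only nodal singular fibers, and remove the preimage of a small disc of regular values. Cover the remaining disc of the base by the following regions:

- a boundary collar;
- small discs around the critical values;
- finitely many discs without critical values.

Over each region choose a circle acting by fiberwise translations. Over the collar take $\xi_i$. Around a critical value take the circle of the vanishing cycle, whose action extends over the singular fiber and fixes only the node (cf. [PP]). Pull the functions $\rho$ back from the base. Conditions C1 and C2 hold, and the thick part is empty.

## §3. The results that we use

### 3.1. The list

**A1.** *Connected sums* [KoO]. $Y(X\#\overline{\mathbb{CP}}{}^2)\ge\min(Y(X),0)$.

**A2.** *The curvature estimate* [W], [L1]. Suppose that the unperturbed Seiberg–Witten equations for a metric $g$ and a $\mathrm{Spin}^{\mathbb C}$ structure with Chern class $k$ have a solution, and that the self-dual part $k^+$ is non-zero. Then $s_g$ is negative somewhere, and $\int s_g^2\ge32\pi^2(k^+)^2$.

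**A3.** *Symplectic manifolds* [Ta], [Liu], [OO], [Li]. Let $K$ be the canonical class of $(X,\omega)$. If $b^+>1$, the equations for the canonical structure have a solution for every metric. If $b^+=1$, they have a solution for every metric such that $K^+\cdot[\omega]>0$.

The manifold $X$ admits positive scalar curvature if and only if it is rational or ruled. Otherwise $c_1^2(X_{\min})$ depends only on the oriented diffeomorphism type of $X$, and $K^2\ge0$, $K\cdot[\omega]\ge0$ on $X_{\min}$.

**A4.** *The Monge–Ampère equation* [CY], [KoR], [TY]. Let $D=\{\mathsf s=0\}$ be a smooth curve in a compact surface $Z$ with a Kähler form $\theta$. In local coordinates with $D=\{z=0\}$, consider the frame formed by $z\log|z|\,\partial_z$, $\partial_w$ and their conjugates. Call a metric on $Z\smallsetminus D$ *tame* if its matrix in these frames is uniformly positive, and is bounded together with all its iterated derivatives along the frame.

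Fix a sufficiently small Hermitian norm on $\mathcal O(D)$ and a smooth volume form $\Omega$ on $Z$. Then there is a tame Kähler form
$$\omega=\theta-i\partial\bar\partial\log\log^2|\mathsf s|^2+i\partial\bar\partial u$$
such that
$$\omega^2=\frac{e^u\,\Omega}{|\mathsf s|^2\log^2|\mathsf s|^2},\qquad\int\omega^2=\int\theta^2.$$
For $D=\varnothing$ the terms involving $\mathsf s$ are omitted, and this is the Aubin–Yau theorem.

**A5.** *Surgery formulas.*

1. [FS1], [FS2]. Let $b^+(X)>1$, and let $T$ be a symplectic torus of square zero with $X$ and $X\smallsetminus T$ simply connected. Knot surgery along $T$ with a fibered knot gives a simply connected symplectic manifold. It multiplies the Seiberg–Witten polynomial by the symmetrized Alexander polynomial evaluated at $\exp(2[T])$.
2. [MMS], in the form used in [FPS, Theorem 1 and its proof]. Let $\Lambda\subset X_\infty$ be a torus of square zero whose meridian $\mu$ is null-homologous in the complement. Let $\lambda$ be a push-off of a simple curve on $\Lambda$ generating $H_1(X_\infty)\cong\mathbb Z$, and let $X_n$ be the surgery killing $\lambda+n\mu$. If $k$ is characteristic and $k\cdot\Lambda=0$, then there are classes $k_n$ on $X_n$ with $k_n^2=k^2$ and
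$$SW_{X_n}(k_n)=SW_{X_1}(k_1)\pm(n-1)\sum_jSW_{X_\infty}(k+2j[\Lambda]).$$
For $b^+(X_n)=1$, $b^-(X_n)\le8$, one uses the small perturbation invariants, which are independent of the metric.

### 3.2. The upper estimate

Every conformal class contains a metric of constant scalar curvature realizing $Y[g]$, and for this metric $Y[g]^2=\int s^2$. So A2 gives upper bounds for $Y$. The following consequence is LeBrun's argument from [L1], repeated in the symplectic setting.

**3.2.1. Proposition.** *If a symplectic manifold $X$ is not rational or ruled, then $Y(X)\le-4\pi\sqrt{2c_1^2(X_{\min})}$. The hypothesis is satisfied if $b^+>1$, or if $b^+=1$, $K^2>0$ and $K\cdot[\omega]>0$.*

*Proof.* By A3, $Y(X)\le0$, so we may assume that the canonical class $K_0$ of $X_{\min}$ has positive square. Let $E_j$ be the exceptional classes. Given a metric, choose signs $\varepsilon_j$ so that $\varepsilon_jE_j\cdot K_0^+\ge0$, and put $k=K_0+\sum\varepsilon_jE_j$.

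Reflections in the $E_j$ are induced by diffeomorphisms, so $k$ is the canonical class of a symplectic form. Moreover $k\cdot K_0^+\ge(K_0^+)^2>0$. If $b^+=1$, this places $k^+$ in the component of the positive cone containing $K_0$ and the symplectic class. Thus A3 provides a solution for any value of $b^+$. By the Cauchy–Schwarz inequality $(k^+)^2\ge(K_0^+)^2\ge K_0^2$, and A2 gives the estimate.

In the two cases of the last assertion, A3 and A2 applied to $K$ exclude positive scalar curvature. ∎

### 3.3. Model metrics on the blocks

Put $s_-=\min(s,0)$. On the interior of a product block take the product of complete hyperbolic metrics of finite area. Then $s=-4$ and
$$\int s^2=64\pi^2e(P)e(Q),$$
which is $32\pi^2$ times the weight. On each cusp of a factor the metric is $d\tau^2+e^{-2\tau}\eta^2$, where $\eta$ is the angular form.

**3.3.1. Proposition.** *Suppose that $L=K_Z+D$ is nef, and let $\varepsilon>0$. Then $Z\smallsetminus D$ has a metric with $\int s_-^2\le32\pi^2L^2+\varepsilon$ which, for large $\tau$, equals*
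$$g_m=g_D+d\tau^2+e^{-2\tau}\eta^2.$$
*Here $g_D$ is pulled back from $D$, $\eta$ is a connection form on the normal circle bundle, and $\tau=\log(-\log r)$, where $r$ is the radius in a tubular neighborhood.*

*Proof.* Take a Kähler form $\alpha$ in an ample class and a number $\delta>0$. The class $2\pi L+\delta[\alpha]$ is Kähler. Hence we can choose $\Omega$ so that
$$\theta=\delta\alpha+i\partial\bar\partial\log(\Omega/|\mathsf s|^2)$$
extends to a Kähler form on $Z$. The form $\omega$ given by A4 has Ricci form $-\omega+\delta\alpha\ge-\omega$. So the corresponding metric $g_\omega$ has $s\ge-4$, and
$$\int s_-^2\le16\cdot\tfrac12(2\pi L+\delta[\alpha])^2 .$$
For small $\delta$ this is less than $32\pi^2L^2+\varepsilon/2$.

The metric $g_m$ is tame as well. This is immediate in the local coordinates $(z',w')$ of the normal bundle. The tubular neighborhood map expresses them as smooth functions $z'=z+O(|z|^2)$, $w'=w+O(|z|)$. Therefore every iterated derivative of $\log(z'/z)$ and of $w'-w$ along the frame of A4 is $O(|z|\,|\log|z||^a)$ for some $a$. So the change of coordinates preserves tameness.

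Interpolate linearly between $g_\omega$ and $g_m$ on $b\le\tau\le b+1$, using a fixed cutoff of $\tau-b$. By tameness, the curvature on $\{\tau\ge b\}$ is bounded independently of $b$. The volume of this set is $O(e^{-b})$, so it remains to take $b$ large. ∎

## §4. Proofs of the theorems

### 4.1. Proof of Theorem 2.2.1: the metrics

Fix $\varepsilon>0$. By 3.3, we can choose model metrics on the blocks whose integrals $\int s_-^2$ add up to at most $32\pi^2w+\varepsilon$.

*Normalization.* By compactness, C1 and C2 persist when small positive constants are added to the $\rho_i$. This only shifts the faces of the blocks along their collars. By Sard's theorem we can choose the constants so that, at every point, the differentials of those $\rho_i$ which vanish there are independent. After multiplying all $\rho_i$ by a large number, we may assume the following.

- The field $\xi_i$ is defined on $\{\rho_i\ge-3\}$, and C1, C2 hold with this set in place of $V_i$.
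- At the zeros of $\xi_i$ we have $\rho_i>3$ and $\rho_j<-3$ for $j\ne i$.
- At every point the $d\rho_i$ with $|\rho_i|\le3$ are independent.
- The set $N^+=\{\text{all }\rho_i\le3\}$ is the union of the blocks and their external collars, and the description in 2.2 is valid for $|\rho_i|\le3$.

Next, shift the coordinates $\tau$ on the cusps of the models, rescale the forms $\eta$ accordingly, and multiply all the $\xi_i$ by a common constant. In this way we arrange that the cusp formulas of 3.3 hold for $\tau\ge-3$, with $\eta(\xi_i)=1$. Identify $N^+$ with the part of the models where all $\tau\le3$, so that $\tau=\rho_i$ on the collars.

*An invariant metric.* Fix a smooth function $\beta\colon\mathbb R\to[0,1]$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Put
$$\varphi_\infty(\tau)=\beta(\tau)(e^{2\tau}-1).$$
Define $g_0$ on $N^+$ by replacing the coefficient $e^{-2\tau}$ in each cusp with $(e^{2\tau}-\varphi_\infty(\tau))^{-1}$. The new coefficient is unchanged for $\tau\le0$ and equals $1$ for $\tau\ge1$.

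Extend $g_0$ arbitrarily to $X$. For each $i$ in turn, replace it with
$$\beta(\rho_i+2)\,\bar g_0+(1-\beta(\rho_i+2))\,g_0,$$
where the bar denotes the average over the $i$-th circle. By C1, each step preserves the invariance achieved earlier, and nothing changes on $N^+$. In the end $\xi_i$ is a Killing field on $\{\rho_i\ge-1\}$ for every $i$.

*Stretching the collars.* For large $t$ choose a diffeomorphism $h\colon\mathbb R\to\mathbb R$ with
$$h(\tau)=\tau\ \ (\tau\le1),\qquad h(\tau)=\tau-t+2\ \ (\tau\ge t),\qquad 0<h'\le1,$$
and with $h''$, $h'''$ bounded independently of $t$. Put
$$\tau_i=h^{-1}(\rho_i),\qquad \hat g_t=g_0+\sum_i\bigl(1-h'(\tau_i)^2\bigr)\,d\tau_i^2.$$

*Shrinking the circles.* Choose a smooth function $\varphi\ge0$ which equals $\varphi_\infty$ for $\tau\le t-1$, is non-decreasing on $[t-1,t]$, and is constant for $\tau\ge t$. We can arrange that
$$|\varphi'|+|\varphi''|\le C(1+\varphi)$$
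with $C$ independent of $t$. Define $g_t$ through its dual metric:
$$g_t^{-1}=\hat g_t^{-1}+\sum_i\varphi(\tau_i)\,\xi_i\otimes\xi_i.$$

Let $N_t=\{\text{all }\tau_i\le t-1\}\subset N^+$. On each collar in $N_t$, the term $d\rho_i^2$ has become $d\tau_i^2$, and the coefficient of $\eta^2$ has become $e^{-2\tau_i}$ again. In a product block this happens separately in the two factors. So $(N_t,g_t)$ is isometric to a part of the models, and
$$\int_{N_t}s_-^2\le32\pi^2w+\varepsilon.\tag{1}$$

### 4.2. Proof of Theorem 2.2.1: the estimates

**4.2.1. Lemma.** *The sectional curvature of $g_t$ is bounded below independently of $t$.*

*Proof.* On a small invariant ball $U$ around a zero of $\xi_i$ we have $g_t^{-1}=g_0^{-1}+a\,\xi_i\otimes\xi_i$, where $a>0$ is a constant depending on $t$. This is Cheeger's deformation: $g_t$ is the quotient metric on $(U\times S^1)/S^1$, for a circle of suitable length. By O'Neill's formula its curvature is at least $\min(0,\inf\sec g_0)$.

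Let $p$ be any other point. Put
$$J=\{i\mid\rho_i(p)>-1\},\qquad J_0=\{i\in J\mid\rho_i(p)<3\}.$$
By C1, C2 and the independence of the differentials, there are coordinates $(x,y,z)$ near $p$ with the following properties.

- The coordinates $x$ are the functions $\rho_i$, $i\in J_0$.
- The fields $\partial_y$ form a basis of the space of constant linear combinations of the $\xi_i$, $i\in J$.

The coefficients of $g_0$ do not depend on $y$. In a small such chart, the indices outside $J_0$ contribute nothing to $\hat g_t-g_0$, and for them $\varphi(\tau_i)$ is constant. This constant is zero if $i\notin J$. Finitely many relatively compact charts of this kind, independent of $t$, cover the complement of the balls $U$.

Pass to the coordinates $(\tau,y,z)$. Since $dx_i=h'(\tau_i)\,d\tau_i$ with $0<h'\le1$, the matrix of $\hat g_t$ is uniformly positive and is uniformly bounded together with two derivatives. The same is then true of its inverse $G$. The matrix of $g_t^{-1}$ is $G+\Phi$, where
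$$\Phi=\sum_{i\in J}\varphi(\tau_i)\,\xi_i\otimes\xi_i$$
is non-negative and involves only the $y$-directions. The $\xi_i$ have constant components. Hence every first or second derivative $\partial\Phi$ satisfies
$$-C'(I+\Phi)\le\partial\Phi\le C'(I+\Phi).$$

Fix a point $q$ of the chart and make the constant linear change of coordinates with matrix $A=(I+\Phi(q))^{-1/2}$. It affects only $y$, on which no coefficient depends. The matrix of $g_t^{-1}$ becomes $A(G+\Phi)A$. Since $\|A\|\le1$, this matrix and its first two derivatives are uniformly bounded at $q$. It is also uniformly positive at $q$, because $G+\Phi\ge c_0(I+\Phi)$ for a fixed $c_0>0$. So the curvature at $q$ is bounded independently of $q$ and $t$. ∎

**4.2.2. Lemma.** *The $g_t$-volume of $X\smallsetminus N_t$ tends to zero as $t\to\infty$.*

*Proof.* At a point of this set $\tau_i>t-1$ for some $i$. The length $|\xi_i|$ is the same for $g_0$ and $\hat g_t$, so
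$$d\mathrm{vol}(g_t)\le\bigl(1+(e^{2t-2}-1)|\xi_i|^2\bigr)^{-1/2}\,d\mathrm{vol}(\hat g_t).$$
The total volume of $\hat g_t$ is $O(t^4)$. Outside the balls $U$ the length $|\xi_i|$ is bounded below, so this part contributes $O(t^4e^{-t})$. On the balls $\hat g_t=g_0$, and their contribution tends to zero by dominated convergence. ∎

By (1) and the two lemmas, $\int_Xs_-^2\le32\pi^2w+2\varepsilon$ for large $t$. The Cauchy–Schwarz inequality gives $Y[g]\ge-(\int s_-^2)^{1/2}$ for every metric. Letting $\varepsilon\to0$, we obtain Theorem 2.2.1. ∎

### 4.3. Proof of Theorem 1.3.1

Blow down successively the $(-1)$-curves of $X_\pm$ that are disjoint from $\Sigma_\pm$. This gives pairs $(X'_\pm,\Sigma_\pm)$ whose sum $X'$ satisfies $X\cong X'\#r\overline{\mathbb{CP}}{}^2$.

Suppose that $K+\Sigma_+$ is not nef on $X'_+$. By the cone theorem [KM], it is negative on some extremal ray. The curve $\Sigma_+$ does not span this ray, since its genus is positive. So $\Sigma_+$ is non-negative on the ray, and $K$ is negative on it. By the classification of such rays, one of the following occurs:

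- there is a $(-1)$-curve disjoint from $\Sigma_+$;
- $X'_+=\mathbb{CP}^2$ and $\deg\Sigma_+\le2$;
- $X'_+$ is a $\mathbb{CP}^1$-bundle, and $\Sigma_+$ has degree at most $1$ on a fiber.

Only the last case is possible, and then $\Sigma_+$ is a section. Its complement is a disc bundle, so $X'\cong X'_-$. Thus $X$ is diffeomorphic to a projective surface, and $(*)$ is LeBrun's theorem. The same reasoning applies to $X'_-$.

It remains to consider the case where both classes $L_\pm=K+\Sigma_\pm$ are nef. The neck of the sum, with the rotation of its fibers, is a circle system on $X'$ with two algebraic blocks. By the adjunction formula its weight is $L_+^2+L_-^2=c_1^2(X')$. Theorem 2.2.1, A1 and Proposition 3.2.1 give
$$-4\pi\sqrt{2c_1^2(X')}\le Y(X)\le-4\pi\sqrt{2c_1^2(X_{\min})}.$$
Since $c_1^2(X')\le c_1^2(X_{\min})$, both inequalities are equalities. ∎

### 4.4. Four summands

We shall use four symplectic manifolds $Z_k$, $k=0,2,3,4$, with $e=k$ and $\sigma=-k$. Each contains a symplectic surface $\Sigma$ of genus two and square zero. We write $\Sigma$ as the union of two one-holed tori $H_1,H_2$ and an annulus between them. The standard generators of $\pi_1(H_1)$ and $\pi_1(H_2)$, based in the annulus, are denoted by $u,v$ and $a,b$.

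On a one-holed torus with standard generators $x,y$, the Dehn twists along $x$ and $y$ act by $(x,y)\mapsto(x,yx)$ and $(x,y)\mapsto(xy^{-1},y)$. Let $\phi$ be their product, chosen area-preserving and equal to the identity near the boundary. In its mapping torus, the loop $m$ traced by a boundary point satisfies
$$mxm^{-1}=y^{-1},\qquad mym^{-1}=yx.$$
We refer to these relations as $R(m;x,y)$. In any group they have two consequences.

- **(i)** An element commuting with $m$ and $x$ commutes with $y$.
- **(ii)** If $m$ commutes with $x$, then $x=y=1$. Indeed, then $yx=1$, and so $mym^{-1}=1$.

**The summand $Z_0$.** Let $T$ be a torus with a disc $\Delta$, and let $c,d$ be standard generators of $\pi_1(T\smallsetminus\operatorname{Int}\Delta)$. Take a circle parallel to $c$ outside $\Delta$, and a circle parallel to $a$ in $H_2$. Modify $\Sigma\times T$ in two places.

- Cut along $H_1\times c$ and reglue by $\phi$ acting on $H_1$.
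- Cut along $a\times T$ and reglue by $\phi$ acting on $T\smallsetminus\Delta$.

The product symplectic form survives. The surface $\Sigma$ lies over the center of $\Delta$. By van Kampen's theorem, $\pi_1(Z_0^\circ)$ is generated by $u,v,a,b,c,d$, and the two bundle structures give
$$[c,u]=[c,v]=[c,a]=1,\qquad R(d;u,v),\qquad R(b;c,d).\tag{2}$$

**The summand $Z_2$.** Take tori $T_1,T_2$ with generators $u,v$ and $a,b$, and with coordinate discs $|z|^2\le6$ and $|w|^2\le6$. Cut $T_1\times T_2$ along $u\times T_2$, away from the first disc. Reglue by $\phi$ acting on the complement of the second disc.

The tori $\{w=0\}$ and $\{z=0\}$ are symplectic and meet once. Smooth their intersection inside $|z|^2+|w|^2\le1$, so that the resulting surface misses the origin and is invariant under $(z,w)\mapsto(e^{i\vartheta}z,e^{-i\vartheta}w)$. Then blow up two points of $\{z=0\}$ lying outside the second disc, and let $\Sigma$ be the proper transform.

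The exceptional spheres kill the meridian of $\Sigma$. So $\pi_1(Z_2^\circ)$ is generated by $u,v,a,b$, and $R(v;a,b)$ holds.

**The summands $Z_3$ and $Z_4$.** Let $E$ be an elliptic curve and $n=3$ or $2$. Join $E$ crosswise along a slit to a connected unramified covering of $E$ of degree $n-1$. The result is a curve $\Sigma$ of genus two with a map of degree $n$ onto $E$. We take the handle $H_1$ in the first sheet, so that $\pi_1(H_1)$ maps onto $\pi_1(E)$.

A double or triple covering of smooth curves embeds in a $\mathbb{CP}^1$-bundle over the base (for triple coverings see [CE]). On this ruled surface $K^2=0$ and the numerical classes of $\Sigma$ and a fiber form a rational basis. It follows that $K\cdot\Sigma=-\Sigma^2/n$, and adjunction gives
$$\Sigma^2=k:=\frac{2n}{n-1},\qquad (K+\Sigma)^2=4-k.$$
The class $K+\Sigma$ is nef by the argument of 4.3.

Blow up $k$ points of $\Sigma$ to obtain $Z_k$. The new class $K+\Sigma$ is the pull-back of the old one. The meridian is killed as before, so $\pi_1(Z_k^\circ)=\mathbb Z^2$, generated by $u,v$.

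**4.4.1. Proposition.** *Each $Z_k^\circ$ has an adapted circle system of weight $4-k$.*

*Proof.* For $k=3,4$ take a boundary collar as the only domain.

For $k=0$ take the following domains and fields.

- The part of $\Sigma\times\Delta$ lying in $Z_0^\circ$, with the rotation of $\Delta$.
- The part lying over the central annulus of $\Sigma$, with the rotation of this annulus.
- The part lying over an annular neighborhood $\nu(a)\subset H_2$, with the rotation along $a$.
- The reglued piece $H_1\times\nu(c)$, with the rotation along $c$.

The last domain is prolonged slightly into the second one and terminated there. Its function $\rho$ depends only on the transverse coordinates of $\nu(c)$ and of the central annulus. Each of the other functions depends on one transverse coordinate. Where two domains meet, their fields rotate annuli in different factors, so C1 and C2 hold. The thick part consists of
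$$H_1\times(T\smallsetminus(\Delta\cup\nu(c)))\qquad\text{and}\qquad(H_2\smallsetminus\nu(a))\times(T\smallsetminus\Delta).$$
These are two product blocks of weight $2$.

For $k=2$ put $p=|z|^2$ and $q=|w|^2$, regarded as equal to $6$ outside the discs. Take the following domains and fields.

- $V_1$ is the part over $\nu(u)\subset T_1$, and $\xi_1$ is the rotation along $u$.
- $V_2=\{p\le5,\ p+q\ge2\}$, and $\xi_2$ is the rotation of $z$, lifted to the blow-up.
- $V_3=\{q\le5,\ p+q\ge2\}$, and $\xi_3$ is the rotation of $w$.
- $V_4=\{p+q\le3\}$, and $\xi_4$ generates $(e^{i\vartheta}z,e^{-i\vartheta}w)$.
- $V_0$ is a thin tubular neighborhood of $\Sigma$, and $\xi_0$ rotates its fibers.

Choose the tubular neighborhood to be $\xi_4$-equivariant in $V_4$. For $p+q\ge3/2$ choose it so that $\xi_0=\xi_2$ along $\{z=0\}$ and $\xi_0=\xi_3$ along $\{w=0\}$, using the product structure except near the blown-up points. Obtain $Z_2^\circ$ by removing a thinner concentric tube.

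Let $\rho_0$ depend on the tubular radius, and $\rho_1$ on the transverse coordinate of $\nu(u)$. Let $\rho_2,\rho_3,\rho_4$ depend on $p,q$ and be constant for $p+q\le3/2$. Then C1 holds.

We check C2. Where $p+q\ge3/2$, the axes have been removed, and the fields present at a point belong to the Lie algebra of a torus acting freely near it. Where $p+q\le3/2$, only $\xi_4$ and $\xi_0$ are present. They are independent in $V_0$, because $\xi_4$ has no zeros on $\Sigma$. The only zeros in $Z_2^\circ$ are the origin, which lies in $V_4$ alone, and one point on each exceptional sphere, which lies in $V_2$ alone.

The thick part is the product of the pair of pants $\{p\ge5\}\smallsetminus\nu(u)$ and the one-holed torus $\{q\ge5\}$. Its weight is $2$.

In both cases 2.3 makes the system adapted. ∎

### 4.5. The sums and their fundamental groups

Choose $m\ge1$ and $k_1,\dots,k_m\in\{0,2,3,4\}$ with $k_1\ne0$. Form the symplectic sum $X$ of $S^2\times\Sigma$ with $Z_0,Z_{k_1},\dots,Z_{k_m}$ along $m+1$ parallel copies of $\Sigma$. Match the generators $u,v,a,b$, and use the product framing in each copy of $Z_0$. Then
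$$\chi_h(X)=m,\qquad c_1^2(X)=8m-\sum k_j.$$

The remaining part of $S^2\times\Sigma$ is a neck if $m=1$. If $m>1$, it consists of a product block of weight $4(m-1)$ and collars. By 2.3 and 4.4.1, $X$ has a circle system of weight
$$4+4(m-1)+\sum(4-k_j)=c_1^2(X).\tag{3}$$

**4.5.1. Lemma.** *The manifold $X$ is simply connected. If $m\ge2$, then the neck $\Sigma\times S^1\times[0,1]$ adjacent to $Z_{k_m}^\circ$ contains a Lagrangian torus $\gamma\times S^1$ with simply connected complement.*

*Proof.* Consider first the pieces $Z_0^\circ$ and $Z_{k_1}^\circ$. We claim that $c$ commutes with $b$. For $k_1=3,4$ this follows from (2), since $b$ is a word in $u,v$. For $k_1=2$ it follows from (2) and (i), applied to $R(v;a,b)$.

Now (ii) applied to $R(b;c,d)$ gives $c=d=1$. Applied to $R(d;u,v)$, it gives $u=v=1$. The relations in $Z_{k_1}^\circ$ then give $a=b=1$. So $\pi_1(\Sigma)$ dies.

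The group $\pi_1(Z_k^\circ)$ is normally generated by the loops of a single handle. This handle is $H_1$ for $k=2,3,4$, and $H_2$ for $k=0$, again by (ii). So the groups of all the summands die. The group of the central piece is generated by $\pi_1(\Sigma)$ and any $m$ of the meridians, and therefore $\pi_1(X)=1$.

For $m\ge2$ the same argument shows that $X\smallsetminus Z_{k_m}^\circ$ is simply connected. Let $\gamma$ be a non-separating simple curve in $\Sigma$ disjoint from the distinguished handle of $Z_{k_m}$. Up to homotopy, the complement of $\gamma\times S^1$ is the union of $X\smallsetminus Z_{k_m}^\circ$ and $Z_{k_m}^\circ$ along the connected set $(\Sigma\smallsetminus\gamma)\times S^1$. This set contains the distinguished handle, so the union is simply connected. The torus is Lagrangian because the form on the neck is a product. ∎

### 4.6. Proof of Theorem 1.4.1(2)

Put $m=\lceil(c+2)/8\rceil$, so that $2\le m\le\chi$. The number $8m-c$ lies between $2$ and $\min(9,4m)$. Hence it can be written as $k_1+\dots+k_m$ with $k_j$ as in 4.5, and we get $X$ with $c_1^2=c$ and $\chi_h=m$.

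The torus of Lemma 4.5.1 is homologically essential, because its complement is simply connected. So it becomes symplectic after a perturbation of the form [G]. If $\chi>m$, take the fiber sum with $E(\chi-m)$ along it. The result has $\chi_h=\chi$ and $c_1^2=c$. The complement of a fiber in $E(\chi-m)$ is simply connected, so a parallel copy $T'$ of the torus still has simply connected complement.

Perform knot surgery along $T'$ with the torus knots $T(2,2j+1)$. By A5(1) we obtain simply connected symplectic manifolds $X^{(j)}$ with the same $e$ and $\sigma$. The manifold $X^{(j)}$ has two basic classes differing by a multiple $l[T']$ with $l\ge4j$. Since each manifold has finitely many basic classes, infinitely many diffeomorphism types occur. By Freedman's theorem [F], infinitely many of them share one homeomorphism type.

By (3) and 2.4, each $X^{(j)}$ has a circle system of weight $c$. Since $b^+>1$, Theorem 2.2.1 and Proposition 3.2.1 give
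$$-4\pi\sqrt{2c}\le Y(X^{(j)})\le-4\pi\sqrt{2c_1^2(X^{(j)}_{\min})}\le-4\pi\sqrt{2c}.$$
This determines $Y$, and also shows that $X^{(j)}$ is minimal. ∎

### 4.7. Proof of Theorem 1.4.1(1)

Take $m=1$ and $k_1=k-1$. Then $X$ is simply connected with $b^+=1$ and $b^-=k$, so it is homeomorphic to $\mathbb{CP}^2\#k\overline{\mathbb{CP}}{}^2$ by [F].

The class $[\Sigma]$ lies in the closure of the component of the positive cone containing $[\omega]$. Since $K^2=9-k>0$ and $K\cdot\Sigma=2$, the class $K$ lies in that component too. So Proposition 3.2.1 applies. As in 4.6, $X$ is minimal and has the stated invariant.

*The family.* The part of $Z_0$ lying over $H_1$ is $S^1\times M_1$. Here the circle is $c$, and $M_1$ is the mapping torus of $\phi$. Let $M_\infty$ be the mapping torus of the twist along $v$ alone. Then $M_1$ is obtained from $M_\infty$ by Dehn surgery on a copy of the curve $u$ in a fiber. The slope is $\lambda+\mu$, where $\lambda$ is the fiber framing and $\mu$ is a suitably oriented meridian.

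Let $M_n$ be the surgery with slope $\lambda+n\mu$. For $n\in\mathbb Z\cup\{\infty\}$, let $X_n$ be the result of replacing $S^1\times M_1$ by $S^1\times M_n$ in $X$. The change takes place inside the fourth domain of $Z_0^\circ$. By 2.4, each $X_n$ has a system of weight $9-k$.

*The fundamental group.* Let $n$ be finite. Filling $M_n$ along $d$ gives the boundary of $H_1\times D^2$ with 2-handles attached along $u$ and $v$. These cancel the two 1-handles, so the boundary is $S^3$. Hence $d$ normally generates $\pi_1(M_n)$.

The meridian of $\Sigma$ dies in $Z_{k_1}^\circ$, and $c$ still commutes with $u,v,a$. As in 4.5.1 we get $c=d=1$. This kills $\pi_1(M_n)$, and then $a$ and $b$. Thus $X_n$ is simply connected and homeomorphic to $X$.

*The Seiberg–Witten invariants.* The manifold $X_\infty$ is symplectic by construction. Its first homology is $\mathbb Z$, generated by $u$, so $b^+(X_\infty)=2$. The surgery torus $\Lambda=c\times u$ is Lagrangian, so $K\cdot\Lambda=0$.

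The monodromy of $M_\infty$ preserves the curve $v$. This gives a torus $v\times d$ of square zero which meets $\Lambda$ once. In particular, $\mu$ is null-homologous in the complement of $\Lambda$. By the adjunction inequality, all basic classes vanish on $v\times d$. So among the classes $K+2j[\Lambda]$ only $K$ is basic, and its invariant is $\pm1$ by [Ta].

By A5(2), $X_n$ has a class of square $9-k$ whose invariant equals $\mathrm{const}\pm n$. Hence there are infinitely many diffeomorphism types among the $X_n$. For all but at most one $n$ this invariant is non-zero, so the unperturbed equations have a solution for every metric. Then A2 gives $Y(X_n)\le-4\pi\sqrt{2(9-k)}$, and Theorem 2.2.1 gives the opposite inequality. ∎

## §5. Some generalizations

### 5.1. Several summands

Take finitely many projective surfaces $Z_j$ with smooth, possibly disconnected curves $D_j$ such that the classes $K_{Z_j}+D_j$ are nef. Form a connected symplectic sum $X$ by gluing the components of the curves in pairs. Self-sums are allowed.

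The necks form a circle system of weight $\sum(K_{Z_j}+D_j)^2=c_1^2(X)$. So if $X$ is not rational or ruled, then it is minimal and satisfies $(*)$. By 2.4, the same is true after knot surgeries and sums with elliptic surfaces along invariant tori in the necks, provided that the result is symplectic and is not rational or ruled.

### 5.2. Related invariants

When $Y(X)\le0$, Perelman's invariant $\bar\lambda(X)$ equals $Y(X)$ by [AIL], and $\inf_g\int s_g^2=Y(X)^2$ by [L2]. So Theorems 1.3.1 and 1.4.1 determine these two invariants as well. For example, $\inf_g\int s_g^2=192\pi^2$ for infinitely many smooth structures on $\mathbb{CP}^2\#3\overline{\mathbb{CP}}{}^2$.

## References

[ABBKP] A. Akhmedov, S. Baldridge, R. İ. Baykur, P. Kirk, B. D. Park, *Simply connected minimal symplectic 4-manifolds with signature less than −1*, J. Eur. Math. Soc. 12 (2010).

[AIL] K. Akutagawa, M. Ishida, C. LeBrun, *Perelman's invariant, Ricci flow, and the Yamabe invariants of smooth manifolds*, Arch. Math. 88 (2007).

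[AP] A. Akhmedov, B. D. Park, *Exotic smooth structures on small 4-manifolds*, Invent. Math. 173 (2008).

[BK] S. Baldridge, P. Kirk, *Constructions of small symplectic 4-manifolds using Luttinger surgery*, J. Differential Geom. 82 (2009).

[CE] G. Casnati, T. Ekedahl, *Covers of algebraic varieties I*, J. Algebraic Geom. 5 (1996).

[CG] J. Cheeger, M. Gromov, *Collapsing Riemannian manifolds while keeping their curvature bounded I*, J. Differential Geom. 23 (1986).

[CY] S.-Y. Cheng, S.-T. Yau, *On the existence of a complete Kähler metric on non-compact complex manifolds and the regularity of Fefferman's equation*, Comm. Pure Appl. Math. 33 (1980).

[F] M. Freedman, *The topology of four-dimensional manifolds*, J. Differential Geom. 17 (1982).

[FPS] R. Fintushel, B. D. Park, R. Stern, *Reverse engineering small 4-manifolds*, Algebr. Geom. Topol. 7 (2007).

[FS1] R. Fintushel, R. Stern, *Knots, links, and 4-manifolds*, Invent. Math. 134 (1998).

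[FS2] R. Fintushel, R. Stern, *Six lectures on four 4-manifolds*, IAS/Park City Math. Ser. 15 (2009).

[G] R. Gompf, *A new construction of symplectic manifolds*, Ann. of Math. 142 (1995).

[HK] M. Hamilton, D. Kotschick, *Minimality and irreducibility of symplectic four-manifolds*, Int. Math. Res. Not. (2006).

[IL] M. Ishida, C. LeBrun, *Curvature, connected sums, and Seiberg–Witten theory*, Comm. Anal. Geom. 11 (2003).

[KM] J. Kollár, S. Mori, *Birational geometry of algebraic varieties*, Cambridge Univ. Press, 1998.

[KoO] O. Kobayashi, *Scalar curvature of a metric with unit volume*, Math. Ann. 279 (1987).

[KoR] R. Kobayashi, *Kähler–Einstein metric on an open algebraic manifold*, Osaka J. Math. 21 (1984).

[Kot] D. Kotschick, *Signatures, monopoles and mapping class groups*, Math. Res. Lett. 5 (1998).

[L1] C. LeBrun, *Four-manifolds without Einstein metrics*, Math. Res. Lett. 3 (1996).

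[L2] C. LeBrun, *Kodaira dimension and the Yamabe problem*, Comm. Anal. Geom. 7 (1999).

[Li] T.-J. Li, *Smoothly embedded spheres in symplectic 4-manifolds*, Proc. Amer. Math. Soc. 127 (1999).

[Liu] A.-K. Liu, *Some new applications of general wall crossing formula, Gompf's conjecture and its applications*, Math. Res. Lett. 3 (1996).

[MMS] J. Morgan, T. Mrowka, Z. Szabó, *Product formulas along $T^3$ for Seiberg–Witten invariants*, Math. Res. Lett. 4 (1997).

[OO] H. Ohta, K. Ono, *Notes on symplectic 4-manifolds with $b_2^+=1$, II*, Internat. J. Math. 7 (1996).

[PP] G. Paternain, J. Petean, *Minimal entropy and collapsing with curvature bounded from below*, Invent. Math. 151 (2003).

[S] C. Sung, *Surgery, Yamabe invariant, and Seiberg–Witten theory*, J. Geom. Phys. 59 (2009).

[ST] P. Suárez-Serrato, R. Torres, *A note on collapse, entropy, and vanishing of the Yamabe invariant of symplectic 4-manifolds*, J. Geom. Phys. 86 (2014).

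[Ta] C. Taubes, *The Seiberg–Witten invariants and symplectic forms*, Math. Res. Lett. 1 (1994); *SW ⇒ Gr*, J. Amer. Math. Soc. 9 (1996).

[Ti] G. Tian, *Degeneration of Kähler–Einstein manifolds I*, Proc. Sympos. Pure Math. 54, Part 2 (1993).

[TY] G. Tian, S.-T. Yau, *Existence of Kähler–Einstein metrics on complete Kähler manifolds and their applications to algebraic geometry*, in Mathematical aspects of string theory, World Scientific, 1987.

[W] E. Witten, *Monopoles and four-manifolds*, Math. Res. Lett. 1 (1994).
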